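\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\hF}{\widehat{\mathcal{F}}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pt}{\mathsf{p}}
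\newcommand{\NE}{\mathrm{NE}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Gromov--Witten theory of the Schoen threefold:\\
global holomorphic anomaly equations and the conifold gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Oberdieck and Pixton showed that the Gromov--Witten potentials of the Schoen
Calabi--Yau threefold in a fixed degree over $\p^1$ are quasi-Jacobi forms.
We sum over the degree and prove the BCOV predictions for the absolute
potentials, in all genera and all $19$ K\"ahler parameters.
The potentials are quasi-modular forms on the whole moduli space of the mirror.
They satisfy the holomorphic anomaly equation and the conifold gap condition,
and the genus $1$ potential is given by a closed formula.
The ambiguity which remains in genus $g$ is a joint invariant of two binary
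quartics and two binary sextics. It is fixed by the curves of degree less than $g$ over $\p^1$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Holomorphic anomaly equations}
The Schoen threefold \cite{Sch} is the fiber product
\[ X = R_1 \times_{\p^1} R_2 \]
of two general rational elliptic surfaces. It is a simply connected Calabi--Yau
threefold with $h^{1,1}=h^{2,1}=19$. For $t \in H^2(X,\BC)$ its Gromov--Witten
invariants $\mathsf{N}_{g,\beta}$ define the potentials
\[
\F_g(t) = \frac{\delta_{g0}}{6}\int_X t^3 - \frac{\delta_{g1}}{24}\int_X c_2(X)\, t
+ \sum_{\beta>0} \mathsf{N}_{g,\beta}\, e^{t\cdot\beta}.
\]
Three properties of these series are expected from mirror symmetry \cite{BCOV,YY,HKQ}.
\begin{enumerate}
\item[(i)] A single finitely generated ring of quasi-modular objects contains $\F_g$ for all $g\ge 2$.
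\item[(ii)] The failure of $\F_g$ to be modular is given in terms of lower genera by the holomorphic anomaly equation.
\item[(iii)] At the conifold divisor of the mirror, the polar part of $\F_g$ consists of one universal term.
\end{enumerate}

Oberdieck and Pixton \cite{OP} proved a version of (i) and (ii) relative to $\p^1$.
Let $D$ be the fiber class of $X\to\p^1$, let $W_i$ be the class of the zero section of $R_i$
plus half a fiber, and write
\[ t = t_D D + 2\pi i\,(\tau_1 W_1 + \mathbf{z}_1 + \tau_2 W_2 + \mathbf{z}_2), \]
where $\mathbf{z}_i$ lies in the complexified $E_8$ lattice of $R_i$.
They showed that the contribution $e^{kt_D}\F_{g,k}$ of the curves of degree $k$ over $\p^1$
is given by an $E_8\times E_8$ bi-quasi-Jacobi form $\F_{g,k}$ of index $k$,
and they determined its anomaly.
These results concern one $k$ at a time and do not control the sum over $k$.

In this paper we prove (i), (ii) and (iii) for the full series $\F_g$.

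\subsection{The mirror family}
Let $\CB\cong\BC^{24}$ be the space of tuples $b=(f_1,h_1,f_2,h_2)$ of binary forms
in $u,v$ of degrees $4,6,4,6$. Let $Y_b$ be the fiber product over $\p^1$ of the Weierstrass surfaces
\[ y_i^2 = 4x_i^3 - f_i x_i - h_i, \qquad i=1,2, \]
and let
\[ \Omega_b = \frac{1}{(2\pi i)^3}\, \frac{dx_1}{y_1}\wedge\frac{dx_2}{y_2}\wedge(v\,du-u\,dv). \]
Let $\rho$ be the resultant of the two discriminants $f_i^3-27h_i^2$, and let $\delta_i$
be the reduced equation of the locus where the $i$-th surface is singular.
Each of $\rho,\delta_1,\delta_2$ cuts out an irreducible hypersurface. Over
\[ \CB^\circ = \{ \rho\,\delta_1\delta_2 \neq 0 \} \]
the $Y_b$ form a versal family of smooth Schoen threefolds.

The group $\G = \mathrm{SL}_2\times(\BC^*)^2$ acts on the family. The element
$(\lambda_1,\lambda_2)$ sends $(f_i,h_i)$ to $(\lambda_i^4f_i,\lambda_i^6h_i)$
and multiplies $\Omega$ by $(\lambda_1\lambda_2)^{-1}$.
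A function has \emph{weight} $w$ if it is $\mathrm{SL}_2$-invariant and is multiplied by $(\lambda_1\lambda_2)^w$.
Let $\G_0\subset\G$ be the subgroup $\lambda_1\lambda_2=1$.

Fix a basis $\phi_1,\dots,\phi_{19}$ of $H^2(X,\BQ)$. For $a=(a^0,\dots,a^{19})$ define the homogeneous potentials
\[ \CF_g(a) = (a^0)^{2-2g}\,\F_g\Big(\sum_{i=1}^{19} \frac{a^i}{a^0}\phi_i\Big) + \delta_{g1}\log a^0 . \]
Capital indices run from $0$ to $19$, repeated indices are summed, and $\partial_I = \partial/\partial a^I$.

\begin{thm}\label{Thm1}
The series $\F_0$ converges near the large volume limit.
Over an analytic open subset of $\CB^\circ$ there is a flat basis $\alpha_I,\alpha^I$ of $H^3(Y_b,\BC)$,
symplectic for a constant multiple of the cup product, in which
\begin{equation}\label{special}
\Omega = a^I\alpha_I + \partial_I\CF_0(a)\,\alpha^I .
\end{equation}
\end{thm}

We use this multiple of the cup product as the symplectic form, and we let $P_0$ be the span of the $\alpha^I$.

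Let $F^2\subset H^3(Y_b,\BC)$ be the middle step of the Hodge filtration. The pairs
\[ (b,P), \qquad b\in\CB^\circ, \quad P \text{ a Lagrangian complement of } F^2, \]
form an affine bundle $\CT\to\CB^\circ$. The \emph{ring of quasi-modular forms} of the family is
\[ \CR = \CO(\CT)^{\G_0} = \bigoplus_w \CR_w, \]
graded by weight. It is finitely generated, since $\CT$ is an affine variety and $\G_0$ is reductive.
For Weierstrass elliptic curves the same construction gives $\BC[E_2,E_4,E_6,\Delta^{-1}]$.
Evaluation at $P=P_0$ is the $q$-expansion.
Evaluation at $P=\overline{F^2}$ is the modular completion, a single-valued real analytic function on $\CB^\circ$.

\begin{thm}\label{Thm2}
Every $\F_g$ converges near the large volume limit. For $g\ge2$ there is a quasi-modular form
$\hF_g\in\CR_{2g-2}$ with
\[ \hF_g(b,P_0) = \CF_g(a). \]
\end{thm}

The forms $\hF_g$ are constructed in Section~\ref{Sec_qm}. To state their anomaly equation,
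let $(b,P)\in\CT$ and choose a flat symplectic basis $\alpha_I,\alpha^I$ such that the $\alpha^I$ span $P$.
The coefficients $a^I$ of $\alpha_I$ in $\Omega$ are local coordinates on the deformation space of $(Y_b,\Omega_b)$.
We call them the \emph{$P$-coordinates}, and we let $\partial_I$ be the derivatives in these coordinates with $P$ kept flat.
The other complements of $F^2$ are
\[ P_{\sS} = \mathrm{Span}\big(\alpha^I + \sS^{IJ}\partial_J\Omega\big), \qquad \sS^{IJ}=\sS^{JI}. \]
Let $\vol$ be the contraction of the standard volume form of $\CB$ with a basis of the Lie algebra of $\G_0$.
Up to an additive constant define
\begin{equation}\label{genus1}
\hF_1(b,P) = -\frac12\log\frac{da^0\wedge\dots\wedge da^{19}}{\vol}
- \frac1{12}\log\rho - \frac14\log(\delta_1\delta_2).
\end{equation}

\begin{thm}\label{Thm3}
We have $\CF_1(a)=\hF_1(b,P_0)$ up to a constant.
For all $g\ge2$ the holomorphic anomaly equation holds on $\CT$:
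\[
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\hF_g(b,P_{\epsilon\sS})
= \frac12\,\sS^{IJ}\Big(\partial_I\partial_J\hF_{g-1}
+ \sum_{\substack{g=g_1+g_2\\ g_1,g_2>0}}\partial_I\hF_{g_1}\cdot\partial_J\hF_{g_2}\Big).
\]
\end{thm}

The behavior of $\hF_g$ along the three boundary divisors is as follows.

\begin{thm}\label{Thm4}
Let $g\ge2$.
\begin{enumerate}
\item[(a)] Near a general point of $\{\delta_i=0\}$, adjoin $\sqrt{\delta_i}$ and extend $\CT$
by resolving the threefolds simultaneously. Then $\hF_g$ is regular on the extension.
\item[(b)] Let $b_0$ be a general point of $\{\rho=0\}$, with vanishing cycle $\nu$.
Let $P$ be a flat Lagrangian which contains the Poincar\'e dual of $\nu$ and whose coordinates
have independent differentials at $b_0$. Then
\[ \hF_g(b,P) - \frac{|B_{2g}|}{2g(2g-2)}\Big(2\pi i\int_\nu\Omega_b\Big)^{2-2g} \]
is holomorphic at $b_0$, where $B_{2g}$ is the Bernoulli number.
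\end{enumerate}
\end{thm}

The holomorphic ambiguity is therefore an object of classical invariant theory.

\begin{cor}\label{Cor1}
Let $g\ge 2$ and let the lower genera be given. The anomaly equation and conditions (a) and (b)
determine $\hF_g\in\CR_{2g-2}$ up to a polynomial in $f_1,h_1,f_2,h_2$ of weight $2g-2$.
This polynomial is determined by the quasi-Jacobi forms $\F_{g,0},\dots,\F_{g,g-1}$.
\end{cor}

For $g=2,3,4,5$ these polynomials form spaces of dimension $0,1,1,3$.
In particular, all genus $2$ invariants of $X$ follow from the periods of the mirror without enumerative input.
We do not give a closed formula for the polynomial in general.

\subsection{Earlier work and the proof}
Hosono, Saito and Stienstra \cite{HSS} computed $\F_{0,1}$ and compared it with a three-parameter mirror family.
In higher genus the closest result is \cite{OP}.
For the quintic, (i) and (ii) are theorems of Chang--Guo--Li \cite{CGL} and Guo--Janda--Ruan \cite{GJR},
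and (iii) was recently proven by Chang--Guo--You--Zhang \cite{CGYZ}. Table~\ref{table} compares these results.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Geometry & Parameters & (i), (ii) & (iii) \\ \hline\hline
Quintic & $1$ & \cite{CGL,GJR} & \cite{CGYZ} \\ \hline
Hypersurfaces of degree $6,8,10$ & $1$ & \cite{Lei} & \cite{CGYZ} \\ \hline
Schoen, fixed degree over $\p^1$ & $18$ & \cite{OP} & -- \\ \hline
Schoen, absolute & $\mathbf{19}$ & \textbf{Yes} & \textbf{Yes} \\ \hline
\end{tabular}
\caption{Some compact Calabi--Yau threefolds. The last row is new.}
\label{table}
\end{table}

The proof has three steps.
\begin{enumerate}
\item[(1)] We embed $X$ in a Fano fivefold of Picard rank $19$ and localize on an orbifold master space over it.
This shows that the Feynman sums of the $\F_g$ are rational functions on a $19$-dimensional torus $M$,
with poles only along $\rho=0$.
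\item[(2)] A point of $M$ describes a mirror threefold together with extra data, including one nodal fiber on each surface.
We use the main theorem of \cite{OP} to show that the Feynman sums do not depend on these data.
\item[(3)] The conifold divisor is irreducible, and one of its branches is the wall at which the zero section of $X$ is flopped.
There the gap can be read off from the multiple cover formula.
\end{enumerate}

Deducing finite generation from polynomiality on a larger space is the strategy of \cite{CGL}.
Our master space is a root stack over a deformation to the normal cone of the kind used by Fan and Lee \cite{FL}.
The localization argument is due to Givental \cite{Gi,CGT}, and formal splittings of the quantum connection
are used in a similar way by Iritani \cite{Ir2}.
The formulation of the anomaly equation by Lagrangian complements follows \cite{ABK,AMSY,CI}.
The genus $0$ input is mirror symmetry for del Pezzo surfaces \cite{GHK,Jo,LZ}.
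Sakai \cite{Sa} related $E_8$-Jacobi forms to covariants of a quartic and a sextic,
and Corollary~\ref{Cor1} fits with his result.

From \cite[Thm.1 and Sec.6.3]{OP} we use exactly the following.
\begin{enumerate}
\item[(OP1)] Each $\F_{g,k}$ is holomorphic on $(\BH\times\BC^8)^2$ and invariant under $W(E_8)^2$.
\item[(OP2)] In degree $0$ over $\p^1$, the only nonzero invariants are those of genus $1$
in $\ell$ times a fiber of $X\to R_1$ or $X\to R_2$. They equal $12\sum_{d|\ell}d^{-1}$.
\end{enumerate}

\subsection{Overview of the paper}
In Section~\ref{Sec_Feyn} we define Feynman sums and compare them with Givental's matrix action.
In Section~\ref{Sec_master} we study the master space.
In Section~\ref{Sec_mirror} we identify the mirror family and prove Theorem~\ref{Thm1}.
Theorem~\ref{Thm2} is proven in Section~\ref{Sec_qm}.
Section~\ref{Sec_con} treats the conifold divisor and contains the proofs of
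Theorems~\ref{Thm3} and~\ref{Thm4} and of Corollary~\ref{Cor1}.

\subsection{Conventions}
Cohomology has complex coefficients, classes in $H^{k}$ have degree $k/2$, and $z$ has degree $1$.
An insertion $v(z)$ at a marking stands for $v(-\psi)$.
On orbifold curves $\psi$ is the cotangent class of the coarse curve.
Signs arising from odd classes are suppressed.
For a divisor class $p$, the derivation $\partial_p$ multiplies the Novikov monomial of $\beta$ by $p\cdot\beta$,
and $\hat p = p+z\partial_p$.

\section{Feynman sums}\label{Sec_Feyn}
\subsection{Change of Lagrangian}
In this section we take \eqref{special} as the definition of a function $\Omega(a)$ with values in a symplectic vector space.
We identify the tangent space at $a$ with $F^2=\mathrm{Span}(\partial_I\Omega)$.
For $2g-2+n>0$ define symmetric tensors $\CF^{\sS}_{g,n}$ by $\CF^0_{g,n}=\partial^n\CF_g$ and
\[
\Psi^{\sS}(x) := \exp\Big(\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}\CF^{\sS}_{g,n}(x,\dots,x)\Big)
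= \exp\Big(\frac\hbar2\sS^{IJ}\partial_{x^I}\partial_{x^J}\Big)\Psi^0(x).
\]
Thus $\CF^{\sS}_{g,n}$ is a finite sum over stable graphs, with derivatives of the $\CF_{g'}$ at the vertices and $\sS$ on the edges.
We call it the \emph{Feynman sum at $P_{\sS}$}. The exponential form shows:
\begin{equation}\label{additive}
\CF^{\sS+\sS'}_{g,n} \text{ is the graph sum with vertices } \CF^{\sS}_{g',n'} \text{ and edges } \sS'.
\end{equation}
The next lemma is well known \cite{ABK,CI}.

\begin{lemma}\label{L_jet}
Let $\sS$ depend on $a$, and let $\nabla^{\sS}$ be the connection on $F^2$ obtained by projecting $d$ along $P_{\sS}$.
\begin{enumerate}
\item[(a)] If $P_{\sS}$ is constant, then $\CF^{\sS}_{g,n+1}$ is the derivative of $\CF^{\sS}_{g,n}$ in the $P_{\sS}$-coordinates.
\item[(b)] If $\nabla^{\sS}$ has matrix $\Theta$ in a frame $e_I=e_I^J\partial_J$, then
\[ \CF^{\sS}_{1,1} = d\CF_1+\tfrac12 d\log\det(e_I^J)-\tfrac12\tr\Theta. \]
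\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_{IJK}=\partial_I\partial_J\partial_K\CF_0$. Since $\partial_I\partial_J\Omega=C_{IJK}\alpha^K$, we have
\[ \nabla^{\sS}_K\partial_I=-C_{KIL}\sS^{LJ}\partial_J. \]
Together with $\CF^{\sS}_{1,1}=d\CF_1+\frac12\sS^{IJ}C_{IJK}da^K$ this gives (b).
If $P_{\sS}$ is constant, then $\partial_K\sS^{IJ}=\sS^{IL}C_{LKN}\sS^{NJ}$ and the $P_{\sS}$-coordinates are affine for $\nabla^{\sS}$.
So $\nabla^{\sS}$ attaches a new leg to a graph either at a vertex, or at a new trivalent genus $0$ vertex on an edge or a leg.
These are all the stable graphs with one more leg.
\end{proof}

\subsection{Matrix actions}\label{Sub_action}
Let $V$ be a free module with a perfect pairing $\eta$. A \emph{theory} $\Lambda$ on $V$ is a collection of symmetric
$n$-linear forms $\Lambda_{g,n}$ on $V[[z]]$, for $2g-2+n>0$, each vanishing on high powers of $z$.
Its partition function is $\exp\sum\hbar^{g-1}\Lambda_{g,n}(\mathbf t^n)/n!$.
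Its translate by $T\in zV[[z]]$ has the forms $\sum_m\Lambda_{g,n+m}(\dots,T^m)/m!$.
Our examples are ancestor theories, in which $\psi$ is pulled back from $\overline M_{g,n}$.

A $z$-linear isomorphism $A:V'[[z]]\to V[[z]]$ is \emph{unitary} if it preserves the forms $\eta(v(-z),v'(z))$.
We then let $\Lambda\cdot A$ be the sum over stable graphs with $\Lambda$ at the vertices, $A$ on the legs, and
\[ \mathsf E_A=\frac{(A(z)\otimes A(w))\eta'^{-1}-\eta^{-1}}{z+w} \]
on the edges. Since $\mathsf E_{AU}=\mathsf E_A+(A\otimes A)\mathsf E_U$, we have $(\Lambda\cdot A)\cdot U=\Lambda\cdot(AU)$.
If $A$ fixes the unit, the action preserves the string equation \cite[Sec.2]{PPZ}.

Consider a Gromov--Witten theory, possibly orbifold or twisted, and a point $\gamma$ of its state space.
The fundamental solution is
\[ L_\gamma(z)v=v+\sum_b\Big\langle\!\Big\langle v,\frac{\varphi_b}{z-\psi}\Big\rangle\!\Big\rangle_{0,\gamma}\varphi^b, \]
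where $\varphi_b,\varphi^b$ are dual bases. We recall four standard facts \cite{CG,Ts}.
\begin{enumerate}
\item[(G1)] $L_\gamma$ is unitary, and $\hat p\,L_\gamma=L_\gamma\nabla_p$ for $\nabla_p=z\partial_p+(p+\partial_p\gamma)\ast_\gamma$.
\item[(G2)] The genus $0$ two-point descendent tensor is $\mathsf E_{L_\gamma}$.
\item[(G3)] The tangent space at a point of the Lagrangian cone is $L_\gamma V[[z]]$ for a unique $\gamma$,
and the point lies in $zL_\gamma V[[z]]$.
\item[(G4)] In a stable correlator at $\gamma$, a descendent insertion $v(z)$ equals the ancestor insertion
$[L_\gamma^{-1}v]_+$, where $[\ ]_+$ discards the negative powers of $z$.
\end{enumerate}

\subsection{Graded matrices}\label{Sub_graded}
Let $\phi^i\in H^4(X)$ be dual to $\phi_i$ and let $\pt$ be the point class.
The degree $1$ part of $H^{\ev}(X)[z^{\pm1}]$ is symplectic for $\mathrm{Res}_z\,\eta(v(-z),v'(z))$, with symplectic basis
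\[ \alpha_0=z\1,\quad \alpha_i=\phi_i,\quad \alpha^i=z^{-1}\phi^i,\quad \alpha^0=-z^{-2}\pt. \]
Let $L_t$ be the fundamental solution of $X$ at $t=a^i\phi_i/a^0$, with the Novikov variables absorbed in $t$.
It preserves $P_0=\mathrm{Span}(\alpha^I)$, and the divisor equation gives $a^0L_t(z\1)=\Omega(a)$.

Let $\Lambda^a$ be the ancestor theory of $X$ at $t$, translated by $(a^0-1)z\1$.
Let $B$ be a degree-preserving unitary automorphism of $H^*(X)[z]$ with $B\1=a^0\1$.
Then $e_I=L_tB\alpha_I$ is a basis of $F^2$, and $L_tB(P_0)=P_{\sS}$ for a unique $\sS$.
For the quintic, the following comparison is due to \cite{CGL}.

\begin{lemma}\label{L_graded}
The partition function of $\Lambda^a\cdot B$ at $x^I\alpha_I$ equals $\Psi^{\sS}(x^Ie_I)/(1+x^0)$.
\end{lemma}
\begin{proof}
We write all tensors in the frame $L_t\alpha_I$, and we put $\hat a=a^0+x^0$.
Let $\CZ$ be the partition function of $\Lambda^a$. The dilaton and divisor equations and $\chi(X)=0$ give
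\[ \hat a\,\CZ(x^I\alpha_I)=a^0\,\Psi^0(x). \]
Factor $B=A_{\sS}\,C\,B_0$, where $B_0$ does not depend on $z$, and
\[ A_{\sS}\alpha^I=\alpha^I+\sS^{IJ}\alpha_J,\qquad C\phi_i=\phi_i+c_iz\1,\qquad C\pt=\pt+c_iz\phi^i. \]
The operators $A_{\sS}$ and $C$ fix the other basis vectors and $H^3(X)$. Their edge terms are
\begin{align*}
\mathsf E_{A_{\sS}}&=\sS^{IJ}\alpha_I\otimes\alpha_J-\sS^{0J}(\1\otimes w\alpha_J+z\alpha_J\otimes\1),\\
\mathsf E_C&=c_i(\1\otimes\phi^i+\phi^i\otimes\1).
\end{align*}

First restrict $\CZ$ to the insertions $\epsilon\1+x^I\alpha_I+y^Iz\alpha_I$. There $A_{\sS}$ acts by $e^{\hbar\mathsf D}$,
and the string equation reads $\mathsf L\CZ=0$, where
\[ \mathsf D=\tfrac12\sS^{IJ}\partial_{x^I}\partial_{x^J}-\sS^{0J}\partial_\epsilon\partial_{y^J},\qquad
\mathsf L=\hat a\,\partial_\epsilon+y^I\partial_{x^I}. \]
These operators commute. If $\mathsf LG=0$, then $\hat a\,\partial_\epsilon\partial_{y^J}G=-\partial_{x^J}G$ at $y=0$, and hence
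\[ \hat a\,\mathsf DG=\tfrac12\sS^{IJ}\partial_{x^I}\partial_{x^J}(\hat aG)\quad\text{at }y=0. \]
Applying this to $G=\mathsf D^k\CZ$ for all $k$ shows that $\CZ'=\CZ\cdot A_{\sS}$ satisfies $\hat a\,\CZ'(x^I\alpha_I)=a^0\Psi^{\sS}(x)$.

Next restrict $\CZ'$ to $\epsilon\1+x^I\alpha_I+y_i\phi^i$. At $\epsilon=0$ it is independent of $y$ for degree reasons.
By the string equation it therefore equals $\exp(\epsilon x^iy_i/\hbar\hat a)\,\CZ'(x^I\alpha_I)$.
At $\epsilon=y=0$ the operator $\exp(\hbar c_i\partial_\epsilon\partial_{y_i})$ multiplies it by $\sum_k(c_ix^i/\hat a)^k$.
The result is $a^0\Psi^{\sS}(x)/(\hat a-c_ix^i)$.
Finally, if $x^I\alpha_I=B(x'^I\alpha_I)$ then $\hat a-c_ix^i=a^0(1+x'^0)$.
\end{proof}

\section{A Fano master space}\label{Sec_master}
\subsection{Definition}
Contracting the zero section of $R_i$ gives a del Pezzo surface $S_i$ of degree $1$, with anticanonical class $\kappa_i$.
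Hence $X$ is the transverse intersection of two smooth nef divisors $\{\mathsf s_i=0\}$, of class $D_i=\kappa_i+D$, in the Fano variety
\[ Z=S_1\times S_2\times\p^1. \]
We have $D_1+D_2=c_1(Z)$ and $H^2(Z)\cong H^2(X)$. Let
\[ M=\Hom(H_2(Z,\BZ),\BC^*), \]
with coordinates $Q=(Q_1,Q_2,s)$ corresponding to the three factors.
Let $M^\circ\subset M$ be the open set where
\begin{equation}\label{Mcirc}
u_1\neq1,\qquad u_2\neq1,\qquad (1-u_1)(1-u_2)\neq s
\end{equation}
for all eigenvalues $u_i$ of quantum multiplication by $\kappa_i$ on $H^*(S_i)$ at $Q_i$.

Let $\p_i\to Z$ be the weighted projectivization of $\CO(D_i)\oplus\CO$, with coordinates $\mathsf x_i,\mathsf w_i$ of weights $2,1$.
Let $\omega_i$ be the class of $\{\mathsf w_i=0\}$ and let $\xi_i=2\omega_i+D_i$.
The line bundle $\CO(\xi_i)$ is pulled back from the coarse space.
It is nef, since it restricts to $\CO(D_i)$ on its divisor $\{\mathsf x_i=0\}$. Define
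\[ \CW=\{\mathsf x_i\mathsf y_i=\mathsf w_i^2\mathsf s_i,\ i=1,2\}\subset\p_1\times_Z\p_2\times\BC^2, \]
where $\mathsf y_1,\mathsf y_2$ are the coordinates on $\BC^2$. This is a smooth orbifold, proper over $\BC^2$, and
\[ c_1(\CW)=\tfrac12(D_1+D_2+\xi_1+\xi_2) \]
is the restriction of an ample class on $\p_1\times_Z\p_2$.

Let $\BC^*$ act with weight $1$ on $\mathsf x_i$ and weight $-1$ on $\mathsf y_i$. We set the equivariant parameter $\lambda$ to $1$.
The fixed component $\{\mathsf x_i=\mathsf y_i=0,\ i=1,2\}$ is $X$.
On it $\omega_i=0$, and the normal bundle has Chern roots $1+D_1,1+D_2,-1,-1$.
On every other fixed component $\xi_1+\xi_2$ has weight $-1$ or $-2$.
Let $V$ be the equivariant Chen--Ruan cohomology of $\CW$ at $\lambda=1$.
It is the direct sum of the Chen--Ruan cohomologies of the fixed components.

A curve with class $\beta$ on $Z$ and degrees $j_i\in\frac12\BZ$ against $\omega_i$ has Novikov monomial $Q^\beta r^j$.
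We write $d_i=D_i\cdot\beta$ and $n_i=d_i+2j_i\ge0$. The monomial has degree $\frac12\sum_i(d_i+n_i)$.
Let $\mathbb K$ be the fraction field of the completed Novikov ring.

\subsection{Polynomiality}
Let $\sum_\beta Q^\beta J_\beta(z)=L_0\1$ be the small $J$-function of $Z$. Define
\begin{equation}\label{IW}
I_{\CW}=\sum_{\beta,j}Q^\beta r^jJ_\beta\prod_{i=1}^2\left(\prod_{k=1}^{n_i}\frac{\xi_i+kz}{\xi_i+\lambda+kz}\cdot
\frac{\prod_{c\le0}(\omega_i+cz)}{\prod_{c\le j_i}(\omega_i+cz)}\right)\1_j,
\end{equation}
where $c\in j_i+\BZ$ and $\1_j$ is the unit of the twisted sector labeled by $j$ modulo $\BZ^2$.
Without the factors $\xi_i+kz$, the series $zI_{\CW}$ lies on the equivariant Lagrangian cone of $\p_1\times_Z\p_2$,
by the mirror theorem for toric stack bundles \cite{JTY}.
Quantum Lefschetz for nef line bundles pulled back from the coarse space \cite{CCIT} inserts these factors
and shows that $zI_{\CW}$ lies on the cone of $\CW$.

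The series \eqref{IW} is homogeneous of degree $0$, and nonconstant Novikov monomials have positive degree.
Hence $I_{\CW}=\1+\gamma/z+O(z^{-2})$ at $z=\infty$, where $\gamma$ is a polynomial in the Novikov variables,
homogeneous of degree $1$ and without constant term. It follows that
\[ I_{\CW}=L^{\CW}\1, \]
where $L^{\CW}$ is the fundamental solution of $\CW$ at $\gamma$. Let $\Lambda^{\CW}$ be the ancestor theory at $\gamma$.

\begin{lemma}\label{L_poly}
The correlators of $\Lambda^{\CW}$ and the matrices of the operators $\nabla_p$ are polynomials in the Novikov variables.
\end{lemma}
\begin{proof}
Keep $\lambda$ as a variable of degree $1$. The moduli spaces of stable maps are proper over $\BC^2$,
so equivariant integrals lie in $\lambda^{-2}\BC[\lambda]$.
A correlator with fixed homogeneous insertions is homogeneous, so its Novikov degree is bounded.
\end{proof}

\subsection{Localization}
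Keeping in the localization formula \cite{GP} only the maps into the fixed locus defines the \emph{local} theory on $V$.
It is the direct sum of the theories of the fixed components, twisted by the inverse Euler classes of their normal bundles.
From now on rational functions of $z$ are expanded at $z=0$.

\begin{prop}\label{P_loc}
There is a point $\gamma'$, vanishing modulo the Novikov variables, with the following property.
Let $L^{\mathrm{loc}}$ be the local fundamental solution at $\gamma'$. Then
\[ A=(L^{\mathrm{loc}})^{-1}L^{\CW} \]
has no negative powers of $z$. Moreover $\Lambda^{\CW}=\Lambda^{\mathrm{loc}}\cdot A$,
where $\Lambda^{\mathrm{loc}}$ is the local ancestor theory at $\gamma'$ translated by $z(A\1-\1)$.
\end{prop}
\begin{proof}
In a fixed stable map, call a connected component of the union of the irreducible components mapping to the fixed locus a \emph{vertex}.
Any other component covers an orbit closure. It has at most two special points, and the cotangent lines there have nonzero weight.
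By the splitting axiom, cutting a node between a vertex and such a component factors the localization contribution,
with $(-\psi-\psi')^{-1}\eta^{-1}$ inserted at the node.

A descendent insertion $1/(z-\psi)$ contributes only negative powers of $z$ if its marking lies on a vertex,
and only nonnegative powers otherwise. Hence the sums over the genus $0$ trees which can be attached to vertices are:
\begin{itemize}
\item $\mathbf t=[zL^{\CW}\1]_+-z\1$ for a tail, that is, a tree carrying only $\gamma$-markings;
\item $[L^{\CW}v]_+$ for a tree carrying in addition one marking with insertion $v$;
\item the part of $\mathsf E_{L^{\CW}}$ which is regular in both variables for a tree joining two points on vertices, by (G2).
\end{itemize}
The first two expressions include the case of a marking on the vertex itself.

The polar part of $zL^{\CW}\1$ comes from a vertex which carries the descendent marking and any number of tails.
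So $zL^{\CW}\1$ is the point of the local Lagrangian cone over $z\1+\mathbf t$.
In the same way $L^{\CW}v$ is a tangent vector at this point.
By (G3) we obtain $\gamma'$ and the first claim. The operator $A$ is unitary by (G1).

For stable $(g,n)$, sort the fixed loci by the stable graph formed by those vertices which survive in $\overline M_{g,n}$.
The rest of the curve consists of trees of the three kinds above.
At each surviving vertex write $\mathbf t=\gamma'+(\mathbf t-\gamma')$ and apply (G4).
Since $(L^{\mathrm{loc}})^{-1}=1+O(z^{-1})$, the legs become $Av$ and the insertions $\mathbf t-\gamma'$ become $z(A\1-\1)$.
The edges become $\mathsf E_A$, because
\[ \mathsf E_{L^{\CW}}=\mathsf E_{L^{\mathrm{loc}}}+(L^{\mathrm{loc}}\otimes L^{\mathrm{loc}})\mathsf E_A \]
and the first term is purely polar. The new insertions are divisible by $\psi$,
so the ancestor classes at the other markings are not changed by adding them.
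\end{proof}

The twisting class of the component $X$ is $1$ plus terms of positive degree,
and $\overline M_{g,n}(X,\beta)$ has virtual dimension $n$.
Let $\gamma'_k$ be the degree $k$ part of $\gamma'|_X$.
Then $e^{-\gamma'_0/z}L^{\mathrm{loc}}$ does not lower degrees on $H^*(X)((z))$,
and its degree-preserving part is the untwisted fundamental solution at $\gamma'_1$.

On the other hand, only $j\in\BZ_{\ge0}^2$ contributes to $I_{\CW}|_X$, and that summand has degree at least $j_1+j_2$.
So $e^{\log Q/z}I_{\CW}|_X$ has no terms of negative degree, and its degree $0$ part is
\[ I=e^{\log Q/z}\sum_\beta Q^\beta J_\beta|_X\prod_{i=1}^2\prod_{k=1}^{d_i}(D_i+kz), \]
where $\log Q\in H^2(Z)$. Let $I_0$ be the $H^0$-component of $I$.
Comparing with $I_{\CW}=L^{\mathrm{loc}}A\1$ gives $\gamma'_0=0$ and
\begin{equation}\label{mirror}
(A\1)|_X=I_0\1+\text{higher degree},\qquad zI=\Omega(a),
\end{equation}
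where $a^0=I_0$ and $t=\log Q+\gamma'_1$. This is the mirror map.

\subsection{Splitting}\label{Sub_split}
Fix $m\in M^\circ$. Let $\CO$ be the local ring of $M$ at $m$ after extending scalars to $\BC(r_1^{1/2},r_2^{1/2})$,
and let $K\subset\mathbb K$ be its fraction field.

\begin{lemma}\label{L_split}
There is an orthogonal decomposition $V\otimes\CO[[z]]=\CV_0\oplus\CV_1$, stable under all $\nabla_p$, such that over $\mathbb K[[z]]$
the operator $A$ maps $\CV_0$ onto the summand of $X$ and $\CV_1$ onto the sum of the other summands.
\end{lemma}
\begin{proof}
If a differential operator annihilates $I_{\CW}$, then by (G1) its value at $z=0$ is a relation among the commuting
operators $\nabla_p|_{z=0}$. We denote these operators by $p$. By \eqref{IW} the operator
\[ \hat\omega_i(\hat\xi_i+1)(\hat\xi_i+1-z)-r_i(\hat\xi_i+z)(\hat\xi_i+2z) \]
annihilates $I_{\CW}$. Next, $H^*(Z)$ is generated by divisors. So every relation among divisors in the quantum cohomology of $Z$
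lifts to an operator $\sum_\beta Q^\beta\mathcal P_\beta(\hat p,z)$ which annihilates the $J$-function. For large $N$ the operator
\[ \sum_\beta\prod_{i=1}^2\Big(\prod_{k=0}^{d_i-1}(\hat\xi_i-kz)\prod_{k=d_i}^{N-1}(\hat\xi_i+1-kz)\Big)Q^\beta\mathcal P_\beta(\hat p,z) \]
then annihilates $I_{\CW}$. In both cases the boundary terms vanish because $\xi_i+1$ kills the summands of \eqref{IW} with $j_i<0$.

We apply this to the relation $D^2=s$ and to the characteristic polynomials of $\kappa_1$ and $\kappa_2$.
Altogether we obtain five relations among $\kappa_1,\kappa_2,D,\xi_1,\xi_2$. Their terms of lowest order are
\[ \xi_i-\kappa_i-D,\qquad D^2-s\,\xi_1\xi_2,\qquad\prod_{u_i}(\kappa_i-u_i\xi_i), \]
where $u_i$ runs over the eigenvalues. At a common zero of these forms we have $D=(1-u_i)\xi_i$ for some eigenvalues $u_i$.
By \eqref{Mcirc} the only common zero at $m$ is the origin.

Let $\mathfrak a$ be the ideal generated by the five operators in the $\CO$-algebra which they generate.
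We have shown that $\mathfrak a^N=\mathfrak a^{N+1}$ for large $N$, so $\mathfrak a^N$ is generated by an idempotent.
Hence $V\otimes\CO=V_0\oplus V_1$, where the five operators are nilpotent on $V_0$ and a general linear combination $p$ of them is invertible on $V_1$.
The commutator with $p$ is invertible on $\Hom(V_0,V_1)$ and $\Hom(V_1,V_0)$.
Solving order by order in $z$, we find that the decomposition has a unique $\nabla_p$-stable lift, both over $\CO[[z]]$ and over $\mathbb K[[z]]$.

By (G1) the operator $A$ intertwines $\nabla$ with the local connection.
On the summand of $X$ the five operators raise degrees, since $\gamma'_0=0$.
On the other summands $\xi_1+\xi_2$ is invertible, since it is so modulo the Novikov variables.
Hence the decomposition defined by $A$ also lifts $V_0\oplus V_1$, and the two lifts agree.
\end{proof}

\subsection{Leading terms}
Let $\CV$ be the even part of $\CV_0$ and let $e\in\CV$ be the projection of $\1$.
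Let $\CV^k$ be the set of $v\in\CV$ for which $e^{\log Q/z}L^{\CW}v$ has only terms of degree at least $k$.
Let $\ell_k(v)$ be the term of degree $k$, multiplied by $z^{1-k}$. For $p\in H^2(Z)$ we have
\begin{equation}\label{ell}
\ell_0(e)=zI,\qquad\ell_{k+1}(zv)=\ell_k(v),\qquad\ell_{k+1}(\nabla_pv)=\partial_p\ell_k(v).
\end{equation}
Let $\CN$ be the $\BC(M)$-span of all derivatives of $zI$, and let $\CN_k$ be the span of those of order at most $k$.

\begin{lemma}\label{L_lead}
The spaces $\CN_0,\dots,\CN_3$ have dimensions $1,20,39,40$, and $\CN_3=\CN$.
The symplectic form on $\CN$ takes values in $\BC(M)$. We have $\ell_k(\CV^k)\subset\CN_k\otimes K$.
If $v\in\CV^3$ and $\ell_3(v)\in\CN_2\otimes K$, then $v\in z\CV$.
\end{lemma}
\begin{proof}
Choose monomials $p_1\cdots p_k$ in divisors which form a basis of $H^{\ev}(X)$,
and let $v_b=\nabla_{p_1}\cdots\nabla_{p_k}e$ be the corresponding $40$ vectors, with $k=k_b$.
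Modulo the Novikov variables $Av_b$ is the monomial, so the $v_b$ form a basis of $\CV$ over $K[[z]]$.
For the same reason their leading terms $\partial_{p_1}\cdots\partial_{p_k}(zI)$ are independent over $\mathbb K$.
So $\sum c_b(z)v_b$ has only terms of degree at least $k$ if and only if each $c_b$ vanishes to order $k-k_b$.
This proves the last two claims.

By \eqref{ell} it also shows that each derivative of $zI$ of order $k$ is a $K$-linear combination of the chosen ones with $k_b\le k$.
Up to sign, the pairing of two of the chosen derivatives is the coefficient of $z^{k_b+k_{b'}-3}$ in $\eta(v_b(-z),v_{b'}(z))\in K[[z]]$.
All these elements of $K$ are independent of $r$, so they lie in $\BC(M)$.
\end{proof}

\section{The mirror family}\label{Sec_mirror}
\subsection{Del Pezzo surfaces of degree one}
Consider a rational Weierstrass surface with at most du Val singularities and with a fiber of type $I_1$ at $u=\infty$.
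Let $U$ be the minimal resolution of the affine surface in the coordinates $u,x,y$.
The vanishing cycle at infinity, transported along a large circle, sweeps out a torus $\Gamma_0$,
and $H_2(U,\BZ)/\BZ\Gamma_0$ is the $E_8$ lattice.
Integration of $dx\,du/y$ defines a \emph{period point} in $\Hom(E_8,\BC^*)$.
By the Torelli theorem \cite{GHK2}, surfaces with a marked $I_1$ fiber correspond bijectively to the points of $\Hom(E_8,\BC^*)/W(E_8)$.
The singular surfaces correspond to the root hypertori.

Let $S$ be a del Pezzo surface of degree $1$ with anticanonical class $\kappa$, and let $T_S=\Hom(H_2(S,\BZ),\BC^*)$.
The grading $\deg Q^\beta=\kappa\cdot\beta$ defines an action of $\BC^*$ on $T_S$.
Let $G_\beta$ be the $H^0$-component of the $Q^\beta$-coefficient of the $J$-function of $S$ at $z=1$, and let
\[ \varpi(u)=\sum_\beta(\kappa\cdot\beta)!\,G_\beta\,Q^\beta u^{-\kappa\cdot\beta-1}. \]

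\begin{prop}\label{P_dP}
There are $W(E_8)$-invariant homogeneous polynomials
\[ f_Q=\tfrac1{12}u^4+\dots,\qquad h_Q=-\tfrac1{216}u^6+\dots \]
in $\BC[\NE(S)][u]$ such that the surfaces $y^2=4x^3-f_Qx-h_Q$, $Q\in T_S$, have the following properties.
\begin{enumerate}
\item[(a)] They have at most du Val singularities and an $I_1$ fiber at infinity.
Locally on $T_S$ they have simultaneous resolutions, and the period map is an isomorphism $T_S/\BC^*\to\Hom(E_8,\BC^*)$.
\item[(b)] The integral of $dx/y$ over the cycle vanishing at infinity is $2\pi i\,\varpi(u)$.
\item[(c)] The finite singular fibers lie over the eigenvalues of $\kappa\ast$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a nodal anticanonical curve on $S$. We use three results on the mirror algebra of this pair.
\begin{itemize}
\item It is a graded algebra, free over $\BC[\NE(S)]$ with a basis of theta functions.
Its fiber at $Q=0$ is the cone over a nodal sextic in $\p(1,2,3)$ \cite[Thm.0.2]{GHK}.
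\item Over $T_S$ it is the family of interiors of the universal family of marked pairs, with du Val singularities allowed,
which are deformation equivalent to the given pair. In particular the period map is an isomorphism \cite[Thm.1.8]{LZ}.
\item Let $u$ be the theta function of degree $1$ and let $\tr$ be the coefficient of the theta function $1$.
Then $\varpi(u')=\sum_d\tr(u^d)\,u'^{-d-1}$ \cite[Thm.1.1]{Jo}; see also \cite{Ma}.
The algebra of \cite{Jo}, defined on a toric blowup of the pair, agrees with that of \cite{GHK} by \cite{GS}.
\end{itemize}
By the first result the algebra has generators $u,x,y$ of degrees $1,2,3$ and one relation of degree $6$.
Bringing it to Weierstrass form defines $f_Q$ and $h_Q$.
They are invariant under the monodromy group $W(E_8)$, since the construction is deformation invariant.
If the fiber at infinity has type $I_n$, then $U$ has Euler characteristic $11-n$.
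The second result gives the value $10$, so $n=1$. The other claims of (a) follow from the same result.

For (b), consider one of the formal torus charts of \cite[Sec.2]{GHK}, again on a toric blowup.
There the nonconstant theta functions are sums over broken lines and have no constant term.
The logarithmic volume form of the chart extends to a homogeneous generator of the relative dualizing sheaf,
which on our family is a constant multiple of $dx\,du/y$.
Taking the constant term of a $2$-form kills exact forms and commutes with the Gauss--Manin connection.
Hence $\tr(\varphi)=\int_\Gamma\varphi\,dx\,du/y$ for a flat family of classes $\Gamma\in H_2(U,\BC)$.
Since $\tr(1)$ is constant and the period map is a submersion, $\Gamma$ is a multiple of $\Gamma_0$.
So both sides of (b) have proportional Laurent expansions at infinity. Both begin with $2\pi i/u$.

For (c), let $\sum_kl_k(v)z^{-k}$ be the $H^0$-component of $L_0v$, and put
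\[ \Pi(v)=\sum_kk!\,l_k(v)u^{-k-1},\qquad\text{so that }\Pi(\1)=\varpi. \]
Homogeneity and (G1) give $(k+\deg v)\,l_k(v)=l_{k-1}(\kappa\ast v)$, that is,
\[ \frac{d\Pi}{du}(uv-\kappa\ast v)=(\deg v-1)\,\Pi(v). \]
So $\varpi$ continues analytically away from the $11$ eigenvalues.
For general $Q$ there are $11$ finite nodal fibers. By (b) some branch of $\varpi$ is singular at each of them,
because the monodromy of the elliptic surface is irreducible.
So the discriminant is proportional to the characteristic polynomial for general $Q$, and hence for all $Q$.
\end{proof}

\subsection{The family over $M$}\label{Sub_family}
For $Q=(Q_1,Q_2,s)\in M$, take the surfaces of Proposition~\ref{P_dP} at $Q_1$ and $Q_2$ and identify their bases by
\begin{equation}\label{curve}
(1-u_1)(1-u_2)=s.
\end{equation}
Explicitly, let $c_i(u,v)$ be the homogenization of $(f_{Q_i}(1-u),h_{Q_i}(1-u))$ and define
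\[ \mu:M\to\CB,\qquad\mu(Q)=\big(c_1(u,v),\,c_2(sv,u)\big). \]
By Proposition~\ref{P_dP}(c), $M^\circ$ is the preimage of $\{\rho\neq0\}$.
Over $M^\circ$ the fiber products of the minimal resolutions form locally smooth families of Calabi--Yau threefolds.
Let $\CH$ be their third de Rham cohomology, with its Hodge filtration and its connection.
Let $\widetilde\CB$ be the variety of points of $\CB$ together with an $I_1$ fiber on each of the two surfaces.

\begin{lemma}\label{L_chart}
\begin{enumerate}
\item[(a)] The Kodaira--Spencer map is an isomorphism on $M^\circ$.
\item[(b)] The image of $\G\times M^\circ\to\CB$ contains the general point of every divisor other than $\{\rho=0\}$.
The map is \'etale over $\CB^\circ$ and simply branched over the general points of $\{\delta_1\delta_2=0\}$.
\item[(c)] The general fiber of $\G\times M\to\widetilde\CB$ is an orbit of the product of $W(E_8)^2$ with the finite subgroup of $\G$
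which acts trivially on $\CB$. This subgroup acts on $H^3$ by $\pm1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The projections of the threefold to the two surfaces and to $\p^1$ push the structure sheaf forward to the structure sheaf.
So a trivial first order deformation of the threefold induces a trivial deformation of the whole diagram.
Then both period points are constant. By Proposition~\ref{P_dP}(a) only $s$ and the scalings of $u_1,u_2$ can vary.
By \eqref{curve} these are local coordinates on the space of identifications of the two bases, so they are constant too.
Hence the map is injective, and $h^{2,1}=19$.
On $\CB^\circ$ the same argument shows that the kernel is tangent to the $\G$-orbits, so the family is versal there.

(b) Outside codimension $2$ in $\CB$, both surfaces have at most du Val singularities and at least ten $I_1$ fibers.
The choice of such a fiber on the $i$-th surface determines the coordinate $u_i$ up to scaling.
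If $\rho\ne0$, the relation between $u_1$ and $u_2$ can be scaled to the form \eqref{curve}
unless the pole of one coordinate is the zero of the other.
If the surfaces have $n$ and $n'$ fibers of type $I_1$, this excludes at most $n+n'<nn'$ choices.
The remaining claims follow from (a) and the Torelli theorem.

(c) The scalings which lead to \eqref{curve} are unique. So the first claim follows from Proposition~\ref{P_dP}(a) and Weyl invariance.
The finite subgroup multiplies $\Omega$ by a sign on all fibers, and $H^3$ is spanned by $\Omega$, its first derivatives and their conjugates.
\end{proof}

We need a second chart. Define $Q_i'$ by $Q_i^\beta=(1-s)^{\kappa_i\cdot\beta}Q_i'^\beta$ and divide $u_i$ by $1-s$.
Then \eqref{curve} becomes
\[ 1-u_1-u_2+(1-s)u_1u_2=0, \]
and $(2\pi i)^3(1-s)\Omega$ is, up to sign, the residue of $\prod_i(dx_i\,du_i/y_i)$ with respect to this equation.
So the family with the form $(1-s)\Omega$ extends across $s=1$, where the two nodal fibers at infinity meet.
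Up to $\G$, the divisor $s=1$ dominates $\{\rho=0\}$, and $\rho$ vanishes simply on it.
In coordinates $u_i^{-1}=\zeta_i\zeta_i'$ at the nodes the equation reads $\zeta_1\zeta_1'+\zeta_2\zeta_2'+\dots=1-s$.
Hence the threefold acquires an ordinary double point, whose vanishing cycle satisfies
\begin{equation}\label{vanishing}
2\pi i\int_\nu(1-s)\Omega=\pm(1-s)+O\big((1-s)^2\big).
\end{equation}

\subsection{Proof of Theorem~\ref{Thm1}}
We first show that $\CH$ is irreducible. By \cite{De} it is a direct sum of complex variations of Hodge structure with irreducible monodromy.
One summand $\CH'$ contains the line $F^3$, and by Lemma~\ref{L_chart}(a) it contains $F^2$.
So either $\CH=\CH'$ or $\CH=\CH'\oplus\overline{\CH'}$.
In the second case $T-1$ has even rank for every monodromy operator $T$.
But by \eqref{vanishing} the Picard--Lefschetz transformation in $\nu$ has rank one.

By Proposition~\ref{P_dP}(b), for small $Q$ the integral
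\[ \frac1{2\pi i}\oint_{|u|=1/2}\varpi_1(1-u)\,\varpi_2(1-s/u)\,\frac{du}u \]
is a period of $\Omega$. Since $d!\,(1-u)^{-d-1}=\sum_k\frac{(d+k)!}{k!}u^k$, it equals $I_0$.
As $\CH$ is irreducible, integration over this cycle identifies $\CH\otimes\BC(M)$ with the span of the derivatives of $I_0$.
That span is also a quotient of $\CN$, and both $\CH$ and $\CN$ have rank $40$.
We obtain an isomorphism of differential modules
\begin{equation}\label{iso}
\CN\cong\CH\otimes\BC(M),\qquad zI\mapsto\Omega.
\end{equation}
By Griffiths transversality and Lemma~\ref{L_lead} it maps $\CN_k$ onto $F^{3-k}$.
By Schur's lemma it maps the symplectic form to a constant multiple of the cup product.

For a Fano variety we have the estimate
\begin{equation}\label{bound}
\|J_\beta(1)\|\le C^{d+1}/d!,\qquad d=c_1\cdot\beta,
\end{equation}
see \cite[Sec.4]{Ir}. So $I$ converges for small $Q$, and by \eqref{iso} its components form a basis of the periods of $\Omega$.
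The theorem now follows from \eqref{mirror} by letting $\G$ act. \qed

\section{Quasi-modularity}\label{Sec_qm}
\subsection{Regularity on $M^\circ$}
We regard the $\CF_g$ as formal series in $Q$ by means of the mirror map \eqref{mirror}.

\begin{prop}\label{P_reg}
Let $P\subset\CH$ be an algebraic Lagrangian complement of $F^2$ near a point $m\in M^\circ$.
In the frame $e_0=\Omega$, $e_i=\partial_{\phi_i}\Omega$, all Feynman sums at $P$ are rational functions on $M$ which are regular at $m$.
\end{prop}
\begin{proof}
Let $\CO$ be as in Section~\ref{Sub_split}. We use the identification \eqref{iso}.

\vspace{4pt}\noindent\textbf{Step 1:} $\ell_k(\CV^k)=F^{3-k}\CH\otimes\CO$ for $k=0,\dots,3$.

The $\CO$-modules $\ell_k(\CV^k)$ are finitely generated and increase with $k$.
By Lemma~\ref{L_lead} we have $\CV^4=z\CV^3$, so by \eqref{ell} the module $\ell_3(\CV^3)$ is stable under the connection.
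It has full rank. A finitely generated torsion $\CO$-module with a connection is zero, and therefore $\ell_3(\CV^3)=\CH\otimes\CO$.
This gives the inclusion $\subset$ for all $k$.
Equality holds for $k=0,1$ by Lemma~\ref{L_chart}(a), and for $k=2$ by the last claim of Lemma~\ref{L_lead}.

\vspace{4pt}\noindent\textbf{Step 2:} A unitary frame.

Let $e^I\in P$ be dual to $e_I$. Then $e^i\in F^1$. By Step 1 there is a map
\[ U_0:H^{\ev}(X)\otimes\CO[[z]]\to\CV \]
which sends $\1,\phi_i,\phi^i,-\pt$ to elements of $\CV^0,\CV^1,\CV^2,\CV^3$ with leading terms $e_0,e_i,e^i,e^0$.
So $AU_0$ does not lower degrees. Its degree-preserving part $B$ satisfies $L_tB\alpha_I=e_I$ and $L_tB\alpha^I=e^I$,
and is therefore unitary. Hence $U_0^*U_0=1+N$, where $N$ raises degrees and has entries in $\CO[[z]]$.
The series $U=U_0(1+N)^{-1/2}$ converges $z$-adically.
It is unitary, hence an isomorphism onto $\CV$, and $AU$ again has leading part $B$.

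On $\CV_1$ and on the odd part of $\CV_0$, choose any trivialization which is the identity modulo $z$,
and correct it in the same way. This extends $U$ to a unitary isomorphism onto $V\otimes\CO[[z]]$.
The odd cohomology of $X$ lies in a single degree.
So on the odd part of $\CV_0$ the operator $AU$ is a constant isometry plus terms of higher degree.

\vspace{4pt}\noindent\textbf{Step 3:} A degree count.

By Lemma~\ref{L_poly} the correlators of $\Lambda^{\CW}\cdot U$ lie in $\CO$. By Proposition~\ref{P_loc},
\[ \Lambda^{\CW}\cdot U=\Lambda^{\mathrm{loc}}\cdot(AU). \]
Consider a correlator with $n\ge1$ insertions taken from the $\alpha_I$.
Since $AU$ is block diagonal, all vertices of a contributing graph belong to $X$.

Call $k-1$ the \emph{excess} of an insertion of degree $k$.
Every leg has nonnegative excess, and so do the two halves of an edge taken together.
The same holds for the insertions of $\gamma'$ and of the translation, by \eqref{mirror}.
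Since $\overline M_{g,n}(X,\beta)$ has virtual dimension $n$, a vertex vanishes unless its total excess is at most $0$.
Hence only the leading terms of $AU$, of $\gamma'$, of the translation and of the twisting class contribute.
So the correlator is that of $\Lambda^a\cdot B$.

By Lemma~\ref{L_graded} the Feynman sums with $n\ge1$ lie in $\CO$. They do not depend on $r$.
The case $n=0$ follows from Euler's identity $\CF^{\sS}_{g,1}(e_0)=(2-2g)\CF^{\sS}_{g,0}$.
\end{proof}

By \eqref{additive}, for $g\ge2$ the Feynman sums $\CF^{\sS}_{g,0}$ define a regular function $\hF_g$
on the bundle of Lagrangian complements over $M^\circ$. Its value at $P_0$ is $\CF_g$.
By Lemma~\ref{L_jet}(b) the form
\begin{equation}\label{theta0}
d\CF_1+\tfrac12d\log\det(e_I^J)
\end{equation}
is rational and regular on $M^\circ$.

The Lagrangian $P_0\subset\CH$ is cut out by linear equations whose coefficients are derivatives of the $a^I$.
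So $\F_g$ for $g\ge2$, and $d\F_1$, are meromorphic near $Q=0$.
A formal power series which is a quotient of convergent ones is convergent. Hence all $\F_g$ converge.

\subsection{Descent}
Extend $\hF_g$ to $\G\times M$ as a function of weight $2g-2$. Using the $P_0$-coordinates, define
\[ \theta=d\CF_1+\frac12d\log\frac{da^0\wedge\dots\wedge da^{19}}{\vol}. \]
The series $I$ is $W(E_8)^2$-equivariant, and the potentials are invariant by (OP1).
So by Lemma~\ref{L_chart}(c) the function $\hF_g$ is rational on $\widetilde\CB\times_{\CB}\CT$, and $\theta$ is rational on $\widetilde\CB$.

\begin{prop}\label{P_desc}
Neither $\hF_g$ nor $\theta$ depends on the two marked nodal fibers.
\end{prop}
\begin{proof}
Let $\CC\subset\BC^{12}$ be the set of pairs $c=(f,h)$ which define a smooth surface with a smooth fiber at $u=0$.
Let $\mathcal U$ be its universal cover, and let $\widetilde{\mathcal U}\to\mathcal U$ be the branched cover given by the choice of a singular fiber.
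We pull back along the dominant map
\[ \CC\times\CC\times\BC^*\to\CB,\qquad(c_1,c_2,s)\mapsto\big(c_1(u,v),\,c_2(sv,u)\big) \]
and expand in $s$.

\vspace{4pt}\noindent\textbf{Step 1:} $\widetilde{\mathcal U}$ is irreducible.

The values of $(f,h)$ at two distinct points can be prescribed independently, and the curve $f^3=27h^2$ is irreducible.
So the monodromy group of the twelve singular fibers over $\CC$ is $2$-transitive.
A small loop around the locus of surfaces with a cuspidal fiber acts by a transposition, and it is contractible in $\CC$.
Hence the monodromy group over $\mathcal U$ is a normal subgroup of the symmetric group which contains a transposition.
In particular it is transitive.

\vspace{4pt}\noindent\textbf{Step 2:} $a^0$ and $t-D\log s$ are power series in $s$ with coefficients holomorphic on $\mathcal U^2$,
and $a^0$ does not vanish at $s=0$.

First let $(c_1,c_2)$ be close to the pair defined by general small $Q_1,Q_2$.
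The marked fibers lie at $v=\epsilon u$ and $u=\epsilon'sv$, with $\epsilon,\epsilon'$ small.
In the coordinates $u-\epsilon'sv$ and $v-\epsilon u$, and after rescaling, our point becomes $\mu(\tilde Q_1,\tilde Q_2,\tilde s)$.
Here $\tilde Q_i$, the ratio $\tilde s/s$ and the scaling factors are holomorphic and nonzero at $s=0$.
So on this open set the claim follows from \eqref{mirror}.

Along any path in $\CC^2$ the threefolds are smooth for small $s\ne0$, so their periods continue analytically.
The shape of the expansions of the $a^I$ in $s$ and $\log s$ is preserved, by the identity theorem.
At $s=0$ the function $(2\pi i)^2a^0$ is a product of two periods of smooth elliptic curves over nonzero integral cycles. So it has no zeros.

\vspace{4pt}\noindent\textbf{Step 3:} At $s=0$ the functions $\tau_1,\tau_2$ map $\mathcal U^2$ to $\BH$.

By (OP2), the value of $\partial\F_1/\partial\tau_1$ at $s=0$ is a nonconstant affine function of the Eisenstein series $E_2(\tau_1)$.
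Since $\theta$ is rational on $\widetilde\CB$, Step 2 shows that this germ extends meromorphically to $\widetilde{\mathcal U}^2$.
Suppose that $\tau_1$ leaves $\BH$. Then it does so along a path which avoids the branch locus,
the poles of the extension and the critical points of $\tau_1$.
This continues $E_2$ analytically across the real axis, which is impossible. The same argument applies to $\tau_2$.

\vspace{4pt}\noindent\textbf{Step 4:} Conclusion.

Let $P$ be a rational section of $\CT\to\CB^\circ$ and write $P=P_{\sS}$ relative to $P_0$.
The $\sS^{IJ}$ are rational expressions in the $a^I$, their derivatives, and the coordinates on $\CB$.
So by Step 2 their expansions in $s$ and $\log s$ have coefficients meromorphic on $\mathcal U^2$.
The coefficients of the tensors $\partial^n\CF_{g'}$ are built from those in Step 2 and from derivatives of the $\F_{g',k}$,
evaluated at the values of $\tau_i,\mathbf z_i$ at $s=0$. By Step 3 and (OP1) they are holomorphic on $\mathcal U^2$.

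Hence each Laurent coefficient in $s$ of the Feynman sum $\hF_g(b,P(b))$ agrees, on an open subset of $\widetilde{\mathcal U}^2$,
with a meromorphic function pulled back from $\mathcal U^2$. By Step 1 they agree everywhere.
So no coefficient depends on the marked fibers. This holds for every $P$, and the same argument applies to $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm2}}
By Proposition~\ref{P_desc}, $\hF_g$ is a rational function on $\CT$ of weight $2g-2$.
By Proposition~\ref{P_reg} and Lemma~\ref{L_chart}(b) it has no polar divisor. So it lies in $\CR_{2g-2}$. \qed

\begin{rmk}
A general element of $\CR$ expands to a quotient of power series.
A finitely generated ring of honest power series containing all $\F_g$, $g\ge2$, is obtained as follows.
Choose $P$ defined over $\BQ$ and regular at the origin of $\mathrm{Spec}\,\BQ[\NE(Z)]$, in the frame used for Lemma~\ref{L_lead}.
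The Feynman sums at $P$ are then power series. By Proposition~\ref{P_reg} their poles lie on a fixed hypersurface $\{\varepsilon=0\}$ with $\varepsilon(0)\neq0$.
By \eqref{additive} all $\F_g$ lie in the algebra generated over $\BQ[\NE(Z)]$ by $\varepsilon^{-1}$, $I_0$ and the entries of $\sS$ in the frame $e_I$.
\end{rmk}

\section{The conifold divisor}\label{Sec_con}
\subsection{The flop}
Let $\sigma\subset X$ be the zero section. It has normal bundle $\CO(-1)^{\oplus2}$, and it is the only curve contracted by $X\to S_1\times S_2$.
We work in the chart $(Q',s)$ of Section~\ref{Sub_family} with the form $(1-s)\Omega$, so that $a^0=(1-s)I_0$.
Let $a_\sigma=a^0\,(t\cdot\sigma)$.

\begin{prop}\label{P_flop}
For small general $Q'$, the $P_0$-coordinates extend to local coordinates near $s=1$.
There $a_\sigma=\pm2\pi i\int_\nu(1-s)\Omega$, and up to holomorphic functions
\[
\CF_0=-\frac12a_\sigma^2\log a_\sigma,\qquad\CF_1=-\frac1{12}\log a_\sigma,\qquad
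\CF_g=\frac{|B_{2g}|}{2g(2g-2)}a_\sigma^{2-2g}\quad(g\ge2).
\]
\end{prop}
\begin{proof}
Let $(x)_k=x(x+1)\cdots(x+k-1)$. Since $D^2=0$, we have Euler's transformation
\[
\sum_ks^k\frac{(x+D)_k(x'+D)_k}{(1+D)_k^2}=(1-s)^{1-x-x'}\sum_ks^k\frac{(1-x+D)_k(1-x'+D)_k}{(1+D)_k^2}.
\]
Indeed, after multiplication by $s^D$ both sides solve the same hypergeometric equation and have the same leading term.
For $\beta_i\in\NE(S_i)$ put $m_i=\kappa_i\cdot\beta_i$, and take $x=\kappa_1+m_1+1$ and $x'=\kappa_2+m_2+1$. At $z=1$ we obtain
\[
(1-s)I=e^{\log(Q',s)}\sum_{\beta_1,\beta_2,k}\frac{s^k}{(1+D)_k^2}\prod_{i=1}^2Q_i'^{\beta_i}J_{\beta_i}\,(1+D_i)_{m_i}\,(D-\kappa_i-m_i)_k.
\]
The terms with $k>\max(m_1,m_2)$ lie in $H^{\ge4}(X)$.
So $a^0$ and $t-\log(Q',s)$ have coefficients in $\BC[s][[Q']]$, and at $Q'=0$ they equal $1$ and $0$.
By \eqref{bound} they converge on a neighborhood of the disc $\{Q'=0,\ |s|\le2\}$. This proves the first claim.

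By the multiple cover formula \cite{FP}, the multiples of $\sigma$ contribute
\[ c_g\,\mathrm{Li}_{3-2g}(e^{t\cdot\sigma}),\qquad c_0=1,\quad c_1=\frac1{12},\quad c_g=\frac{|B_{2g}|}{2g\,(2g-2)!}, \]
to $\F_g$. Let $\F'_g$ be the contribution of all other nonzero classes.
In these classes the invariants of $X$ agree with those of its flop along $\sigma$ \cite{LR}.
The flop is projective, and an ample class on it is negative on $\sigma$.
So for fixed $(\beta_1,\beta_2)\ne0$ only finitely many degrees over $\p^1$ occur. Hence $\F'_g\in\BC[s][[Q']]$.

On the other hand, by Lemma~\ref{L_lead} and Proposition~\ref{P_reg}, the third derivatives of $\F_0$, the first derivatives of $\F_1$
and all $\F_g$ with $g\ge2$ are rational expressions in $Q'$, $s$ and the derivatives of the $a^I$.
So they are meromorphic near the disc, and the same holds for the corresponding derivatives of the $\F'_g$.
A meromorphic germ which lies in the completed local ring is holomorphic.
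Hence the $\F'_g$ are holomorphic near $(Q',s)=(0,1)$. Expanding the polylogarithms at $t\cdot\sigma=0$ gives the stated singular parts.

It follows that one of the periods $\partial_I\CF_0$ is branched along $\{a_\sigma=0\}$, with variation a nonzero multiple of $a_\sigma$.
Near the point considered, periods are branched only along $s=1$. So the two divisors agree,
and by the Picard--Lefschetz formula $a_\sigma$ is a constant multiple of the period over $\nu$.
At $Q'=0$ we have $a_\sigma=\log s$, so \eqref{vanishing} determines the constant.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm4}}
Part (a) follows from Proposition~\ref{P_reg} and Lemma~\ref{L_chart}(b).

In (b), the Lagrangian $P$ is fixed pointwise by the local monodromy.
The Gauss--Manin connection has regular singularities, so $\hF_g(b,P)$ is meromorphic at $b_0$.
It has no poles near $b_0$ away from $\{\rho=0\}$.
This divisor is irreducible, and the order of the pole of the difference in (b) does not change under analytic continuation along it.
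So we may assume that $b_0$ is a general point of the region of Proposition~\ref{P_flop}.

Take $a_\sigma$ as one of the $P_0$-coordinates and write $P=P_{\sS}$ relative to $P_0$.
The matrix $\sS$ is the product of a constant matrix with the inverse of the Jacobian matrix of the $P$-coordinates.
So it is holomorphic at $b_0$. Both Lagrangians contain the dual of $\nu$, so the row and the column of $\sS$ belonging to $a_\sigma$ vanish.
The singular parts in Proposition~\ref{P_flop} depend only on $a_\sigma$.
Hence they do not contribute to any graph with an edge, and $\hF_g(b,P)-\CF_g$ is holomorphic. \qed

\subsection{Proof of Theorem~\ref{Thm3}}
By Proposition~\ref{P_desc} the form
\[ \theta'=\theta+\tfrac1{12}d\log\rho+\tfrac14d\log(\delta_1\delta_2) \]
is rational on $\CB$. By Lemma~\ref{L_chart}(b), outside codimension $2$ the pullback of $\vol$ to $(\G/\G_0)\times M^\circ$
is locally $\sqrt{\delta_1\delta_2}$ times a nowhere vanishing form.
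Since \eqref{theta0} is regular on $M^\circ$, the form $\theta'$ has no pole outside $\{\rho=0\}$.
By Proposition~\ref{P_flop} it has no pole along $\{\rho=0\}$ either.
So $\theta'$ is a polynomial $1$-form on $\CB$. It is invariant under a $\BC^*$-action with positive weights, and hence it is zero.
This proves the genus $1$ formula.

For a flat Lagrangian $P$, Lemma~\ref{L_jet} now shows that the Feynman sums at $P$ of genus $g\ge1$
are the derivatives of $\hF_g(\cdot,P)$ in the $P$-coordinates, with $\hF_1$ given by \eqref{genus1}.
The anomaly equation is the part of \eqref{additive} which is linear in $\sS'$. \qed

\subsection{Proof of Corollary~\ref{Cor1}}
Let $\varphi$ be the difference of two solutions and let $w=2g-2$. By the anomaly equation $\varphi$ does not depend on $P$.
By conditions (a) and (b) it has no pole along the three boundary divisors. So it is a polynomial on $\CB$ of weight $w$.

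Consider the polynomial
\[ \Phi(c_1,c_2,s)=\varphi\big(c_1(u,v),\,c_2(sv,u)\big). \]
If the two solutions have the same coefficients $\F_{g,k}$ for $k\le g-1$, then $\Ph i$ is divisible by $s^{g}$,
by Step 2 in the proof of Proposition~\ref{P_desc}.
Invariance under $(u,v)\mapsto(v,-u)$ and homogeneity in $c_2$ give
\[ \Phi(c_1,c_2,s)=s^w\,\Phi\big(c_1(v,-u),\,c_2(-v,u),\,s^{-1}\big). \]
So the exponents of $s$ which occur in $\Phi$ are symmetric about $w/2=g-1$. Hence $\Phi=0$, and $\varphi=0$. \qed

\end{document}
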